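\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\al}{\alpha}
\newcommand{\tp}{\mathsf{T}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}

\title{On the undecidability of Mahler's measure under iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Mahler measure $M$ maps the algebraic numbers to themselves, and one may ask which numbers have a finite orbit under $M$. We prove that no algorithm answers this question, even for the units of one fixed totally real number field. The reason is that $M$ is universal: every piecewise affine map with dyadic coefficients is reproduced exactly, away from its break locus, by an iterate of $M$ on a suitable group of units. This also disproves the conjecture of Fili, Pottmeyer and Zhang that the logarithms of the iterated Mahler measures of a unit eventually satisfy a linear recursion. In contrast, we show that every algebraic number which is not a unit has a finite orbit, and we bound the size of this orbit.
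\end{abstract}

\maketitle

\section{Introduction}

Let $\al$ be an algebraic number with minimal polynomial $a_dx^d+\cdots+a_0\in\ZZ[x]$ and conjugates $\al_1,\ldots,\al_d$. Its \emph{Mahler measure} is
\[
M(\al)=\abs{a_d}\prod_{i=1}^d\max\{1,\abs{\al_i}\}.
\]
Much of the interest in this quantity comes from Lehmer's question \cite{Lehmer} whether $1$ is a limit of values $M(\al)>1$; see \cite{Smyth} for a survey. Every value $M(\al)>1$ is a \emph{Perron number}, that is, a real algebraic integer which exceeds the absolute values of its other conjugates \cite{AM}. In particular $M$ can be iterated. We write $M^{(n)}$ for the $n$th iterate and
\[
\cO_M(\al)=\{M^{(n)}(\al):n\geq0\}
\]
for the orbit of $\al$. The number $\al$ is \emph{preperiodic} if its orbit is finite, and \emph{wandering} otherwise. A finite orbit ends in a positive integer, a Pisot number or a Salem number.

This dynamical system was introduced by Dubickas \cite{Dub02}, who later found cubic integers with finite orbits of any size \cite{Dub04}. Fili, Pottmeyer and Zhang \cite{FPZ1} extended this to all degrees $d\geq3$ and all norms other than $0,\pm1$. They also described the orbits of quartic units, determined the preperiodic units of degree $d\geq5$ whose Galois group contains $A_d$, and constructed units with arbitrarily long finite orbits. In \cite{FPZ2} they determined which abelian fields, and which fields of degree at most $5$, contain a wandering point. All of these are special cases of one problem: to tell the preperiodic numbers from the wandering ones. In this paper we solve this problem for non-units and prove that it is unsolvable for units.

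The wandering points found in \cite{FPZ1,FPZ2} are all units, and it is left open in \cite{FPZ2} whether a field can contain a wandering point without containing a wandering unit. Our first result shows that it cannot.

\begin{thm}\label{thm:nonunits}
Every algebraic number which is not a unit is preperiodic. More precisely, if $\al\neq0$ is a non-unit of degree $d$, then
\[
\#\cO_M(\al)\leq c(d)\bigl(1+\log\log_2M(\al)\bigr),
\]
where $c(d)$ is an effective constant depending only on $d$.
\end{thm}

The proof is given in \S\ref{sec:nonunits}. The examples in \cite[\S2]{FPZ1} show that the dependence on $M(\al)$ has the right order for each $d\geq3$. For units the situation is entirely different, and this is our main result.

\begin{thm}\label{thm:undecidable}
There are a totally real number field $K$ and units $\eta_0,\eta_1,\eta_2\in K$ such that the set
\[
\{(t_0,t_1,t_2)\in\ZZ^3:\ \#\cO_M(\eta_0^{t_0}\eta_1^{t_1}\eta_2^{t_2})<\infty\}
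\]
is many-one equivalent to the halting problem. In particular, no algorithm decides whether a given unit of $K$ is preperiodic.
\end{thm}

\begin{cor}\label{cor:nobound}
For this field $K$, there is no computable function $f$ such that $\#\cO_M(\al)\leq f(\lceil M(\al)\rceil)$ for all preperiodic units $\al\in K$.
\end{cor}

For a quartic unit $\al$, the sequence $\log M^{(n)}(\al)$ satisfies a linear homogeneous recursion \cite[Corollary 1]{FPZ1}. Fili, Pottmeyer and Zhang conjectured that this is true for every unit, once finitely many terms are omitted \cite[Conjecture 1]{FPZ1}. We show that the conjecture is false.

\begin{thm}\label{thm:recursion}
There is a totally positive unit $\al$ such that for no $k$ does the sequence $(\log M^{(n)}(\al))_{n\geq k}$ satisfy a linear homogeneous recursion with constant complex coefficients.
\end{thm}

Theorems \ref{thm:undecidable} and \ref{thm:recursion} and Corollary \ref{cor:nobound} are proved in \S\ref{sec:undecidable}. They follow from a universality property of $M$. Take finitely many nonconstant affine forms on $\RR^m$ with coefficients in $\ZZ[\frac12]$. The connected components of the set where none of them vanishes are called \emph{chambers}. Declare some chambers to be \emph{halting}, and choose for each other chamber an affine map $\RR^m\to\RR^m$ with coefficients in $\ZZ[\frac12]$. We call these data a \emph{piecewise affine system}, and we write $\Phi$ for the resulting map on the union of the non-halting chambers.

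\begin{thm}\label{thm:universal}
Let a piecewise affine system on $\RR^m$ be given, and let $\Omega$ be a compact subset of the union of its chambers. Then there are a totally real Galois number field $K$, multiplicatively independent totally positive units $\eta_0,\ldots,\eta_m\in K$, and integers $N\geq1$ and $q\geq2$ with the following property. For an integer $t\geq1$ and $y\in t^{-1}\ZZ^m$ put
\[
\al(t,y)=\eta_0^{t}\,\eta_1^{ty_1}\cdots\eta_m^{ty_m}.
\]
\begin{enumerate}[(a)]
\item If $y\in\Omega$ lies in a non-halting chamber, then $qt\,\Phi(y)\in\ZZ^m$ and
\[
M^{(N)}(\al(t,y))=\al(qt,\Phi(y)).
\]
\item If $y\in\Omega$ lies in a halting chamber, then the orbit of $\al(t,y)$ is finite and ends in a quadratic unit.
\end{enumerate}
\end{thm}

The proof takes three steps. In \S\ref{sec:matrices} we attach units to matrices, so that $M$ becomes an operation in which the entries on each diagonal compete and only the largest one counts. In \S\ref{sec:networks} we arrange the outcome of these competitions so that the operation runs an arbitrary network of signed sums. In \S\ref{sec:universal} we compute $\Phi$ by such a network.

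Several ingredients have precedents. That piecewise affine maps of the plane simulate Turing machines is due to Moore \cite{Moore} and to Koiran, Cosnard and Garzon \cite{KCG}, and we use their encoding. Siegelmann and Sontag \cite{SS} proved the analogous fact for networks with piecewise linear gates. In these works, as in the recent result of Gwon \cite{Gwon} on finite orbits of polynomial maps of $\ZZ^{\mathbb N}$, the map is designed for the purpose. Here the map is given, and only the starting point can be chosen. Our way of halting develops an idea from \cite[\S5]{FPZ1}, where a quadratic unit eventually outgrows a Salem number. Dirichlet's unit theorem is used to prescribe the sizes of conjugates, as it is in \cite{FPZ2}.

The units that we construct have very large degree, and we have made no attempt to reduce it. We do not know the least degree in which the conjecture of \cite{FPZ1} fails.

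\section{Finite orbits for non-units and proof of Theorem \ref{thm:nonunits}}\label{sec:nonunits}

The orbit of $0$ is $\{0,1\}$, so let $\al\neq0$ be a non-unit of degree $d$. Then $\abs{a_0a_d}>1$ and $M(\al)\geq\max\{\abs{a_0},\abs{a_d}\}\geq2$. Let $K\subset\mathbb C$ be the Galois closure of $\QQ(\al)$, let $G=\Gal(K/\QQ)$, and put $D=\#G\leq d!$. For $n\geq1$ the number $\beta_n=M^{(n)}(\al)$ is an algebraic integer of $K$.

If $p$ conjugates of $\al$ lie outside the unit circle, then
\[
\abs{N_{K/\QQ}(\beta_1)}=\bigl(\abs{a_d}^{d-p}\abs{a_0}^p\bigr)^{D/d}.
\]
This exceeds $1$. For $0<p<d$ this is clear, while $p=0$ forces $\abs{a_d}\geq\abs{a_0}$ and $p=d$ forces $\abs{a_0}>\abs{a_d}$. By induction $\abs{N_{K/\QQ}(\beta_n)}\geq2$ for all $n\geq1$. We may therefore define
\[
f_n(g)=\frac{\log\abs{g\beta_n}}{\log\abs{N_{K/\QQ}(\beta_n)}}\quad(g\in G),\qquad P_n=\{g\in G:f_n(g)>0\}.
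\]
The values of $f_n$ add up to $1$, and the largest of them is $f_n(1)$, since $\beta_n$ is a Perron number. In particular $1\in P_n$. The Euclidean norm of $f_n$ satisfies
\begin{equation}\label{eq:norms}
D^{-1/2}\leq\norm{f_n}\leq\sum_{g\in G}\abs{f_n(g)}\leq2\sum_{g\in P_n}f_n(g)\leq2Df_n(1).
\end{equation}
For a function $f$ on $G$ write $f^g(h)=f(hg)$. We have $\beta_{n+1}^{[K:\QQ(\beta_n)]}=\pm\prod_{g\in P_n}g\beta_n$. Applying $h\in G$, taking logarithms and normalizing the sum over $h$, we find
\begin{equation}\label{eq:average}
f_{n+1}=\frac1{\#P_n}\sum_{g\in P_n}f_n^g.
\end{equation}
Thus $\norm{f_{n+1}}\leq\norm{f_n}$.

\begin{lemma}\label{lem:dichotomy}
Let $n\geq1$.
\begin{enumerate}[(a)]
\item If $P_n$ is not a subgroup of $G$, then $\norm{f_{n+1}}^2\leq\bigl(1-\frac1{16D^4}\bigr)\norm{f_n}^2$.
\item If $P_n$ is a subgroup of $G$, then $P_{n+1}\supsetneq P_n$ or $M(\beta_{n+1})=\beta_{n+1}$.
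\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=f_n$ and $P=P_n$. In (a) there are $g,h\in P$ with $f(hg)\leq0$, so
\[
f(1)\leq\bigl(f(1)-f(h)\bigr)+\bigl(f(h)-f(hg)\bigr)\leq\norm{f-f^h}+\norm{f-f^g}.
\]
By \eqref{eq:norms}, one of the last two norms is at least $\norm f/(4D)$. All translates of $f$ have the same norm and $1\in P$, so \eqref{eq:average} gives
\[
\norm f^2-\norm{f_{n+1}}^2=\frac1{2(\#P)^2}\sum_{g_1,g_2\in P}\norm{f^{g_1}-f^{g_2}}^2\geq\frac{\norm f^2}{16D^4}.
\]

In (b), formula \eqref{eq:average} shows that $f_{n+1}$ is constant on $P$. Hence $P\subseteq P_{n+1}$, and $P$ fixes the Perron number $\beta_{n+1}$. If $P=P_{n+1}$, then $\beta_{n+1}$ has no other conjugate outside the unit circle, and so it is fixed by $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunits}]
By \eqref{eq:norms} we have $\norm{f_1}\leq2D\log_2M(\al)$ and $\norm{f_n}^2\geq1/D$. Hence case (a) of Lemma \ref{lem:dichotomy} occurs for at most
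\[
B=16D^4\log\bigl(4D^3(\log_2M(\al))^2\bigr)
\]
indices $n$. Since $1\leq\#P_n\leq D$, case (b) cannot occur $D$ times in a row without reaching a fixed point. Therefore $\#\cO_M(\al)\leq2+D(B+1)$.
\end{proof}

\section{Units attached to matrices}\label{sec:matrices}

Let $\Gamma=\FF_3^n$, written additively, and let $X$ be a finite $\Gamma$-set with at least one free orbit. Let $\cM$ be the algebra of rational $X\times X$ matrices $F$ such that $F(i,j)=0$ whenever $i$ and $j$ lie in different orbits. For $\gamma\in\Gamma$ we call the set of positions
\[
D_\gamma=\{(\gamma+j,j):j\in X\}
\]
a \emph{diagonal}. It contains one position from each row. A position may lie on several diagonals, if its orbit is not free.

For $\sigma\in\{\pm1\}^X$ and $\gamma\in\Gamma$, let $(\sigma,\gamma)\in\cM$ be the matrix which has the entry $\sigma_i$ at each $(i,j)\in D_\gamma$ and is zero elsewhere. These signed permutation matrices form a group $G\cong\{\pm1\}^X\rtimes\Gamma$. For $F\in\cM$ and $g=(\sigma,\gamma)\in G$ put
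\[
\langle F,g\rangle=\operatorname{tr}(Fg^\tp)=\sum_{(i,j)\in D_\gamma}\sigma_iF(i,j),\qquad\norm F_1=\sum_{i,j}\abs{F(i,j)}.
\]
We have $\langle Fg^\tp,h\rangle=\langle F,hg\rangle$ and $\sum_{g\in G}\langle F,g\rangle=0$. Let $s(F)$ be the number of $g\in G$ with $Fg^\tp=F$.

We say that a position $(i,j)\in D_\gamma$ \emph{leads} $D_\gamma$ if $\abs{F(i,j)}$ exceeds the sum of the absolute values of all other entries on $D_\gamma$ by at least $1$. The matrix $F$ is \emph{decided} if every diagonal $D_\gamma$ has a leader $(i_\gamma,j_\gamma)$. In this case we put
\[
S_F=\sum_{\gamma\in\Gamma}\sgn F(i_\gamma,j_\gamma)\,\mathbf e_{i_\gamma j_\gamma},\qquad\tau(F)=\tfrac12FS_F^\tp\in\cM,
\]
where $\mathbf e_{ij}$ is the matrix unit. In terms of columns,
\begin{equation}\label{eq:tau}
\tau(F)(\cdot,i)=\frac12\sum_{\gamma:\ i_\gamma=i}\sgn F(i,j_\gamma)\;F(\cdot,j_\gamma).
\end{equation}
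Note that $\norm{\tau(F)}_1\leq\#\Gamma\cdot\norm F_1$. The aim of this section is to realize $\tau$ by the Mahler measure.

\begin{lemma}\label{lem:field}
There is a totally real Galois extension $K/\QQ$ with group $G$.
\end{lemma}

\begin{proof}
Let $K_0$ be the compositum of $n$ cyclic cubic fields with distinct prime conductors. It is totally real with group $\Gamma$. Choose a representative $x$ of each orbit in $X$, and let $K_x\subseteq K_0$ be the fixed field of its stabilizer. Choose distinct rational primes $p_x$ which split completely in $K_0$. By the Chinese remainder theorem there is an integer $a_x\in K_x$ which has valuation $1$ at one prime of $K_x$ above $p_x$, and valuation $0$ at all other primes of $K_x$ above any of the chosen rational primes. Adding a large multiple of the square of the product of the chosen primes, we make $a_x$ totally positive. Put $a_{\gamma+x}=\gamma(a_x)$.

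For each $j\in X$ there is now a prime of $K_0$ at which $a_j$ has valuation $1$ and all other $a_i$ have valuation $0$. So the $a_j$ are independent modulo squares, and $K=K_0(\sqrt{a_j}:j\in X)$ is a totally real Galois field of degree $2^{\#X}\#\Gamma=\#G$. An automorphism of $K$ which restricts to $\gamma$ sends $\sqrt{a_j}$ to $\sigma_{\gamma+j}\sqrt{a_{\gamma+j}}$ for some $\sigma\in\{\pm1\}^X$. This defines an injective homomorphism $\Gal(K/\QQ)\to G$, which is bijective by counting.
\end{proof}

Fix such a field $K\subset\RR$, and let $U$ be its group of totally positive units. Since $U$ is torsion-free, we may regard it as a subgroup of $U\otimes\QQ$, written multiplicatively. The action of $G$ and the logarithm extend to $U\otimes\QQ$.

\begin{prop}\label{prop:units}
For every $\rho\geq1$ there is an injective homomorphism $u\colon\cM\to U\otimes\QQ$ with the following properties.
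\begin{enumerate}[(a)]
\item We have $g\,u(F)=u(Fg^\tp)$ for $g\in G$, and $u(F)\in U$ if $F$ has integer entries.
\item If $F$ is decided, $\norm F_1\leq\rho$, and $t>0$ is a rational number with $u(tF)\in U$, then
\[
M(u(tF))=u\bigl(t'\,\tau(F)\bigr),\qquad\text{where }t'=\frac{2^{\#X}}{s(F)}\,t.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Dirichlet's theorem, the vectors $(\log h^{-1}\varepsilon)_{h\in G}$ with $\varepsilon\in U$ form a full lattice in the hyperplane of vectors with coordinate sum zero. Hence there is a constant $c>0$ such that for every $T>0$ some $\varepsilon\in U$ satisfies
\[
\bigl|\log h^{-1}\varepsilon-T(\delta_{h,1}-1/\#G)\bigr|\leq c\qquad(h\in G).
\]
Fix $T>c\rho\,\#G$ and such an $\varepsilon$, and define
\[
u(F)=\prod_{h\in G}(h^{-1}\varepsilon)^{\langle F,h\rangle}.
\]
Substituting $hg$ for $h$ gives (a). Since $\sum_h\langle F,hg\rangle=0$, we obtain
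\begin{equation}\label{eq:approx}
\bigl|\log g\,u(F)-T\langle F,g\rangle\bigr|\leq c\sum_{h\in G}\abs{\langle F,h\rangle}\leq c\,\#G\,\norm F_1.
\end{equation}
Suppose that $u(F)=1$. Summing the first inequality over $g$ and using $T>c\,\#G$, we see that $\langle F,g\rangle=0$ for all $g$. As the signs $\sigma_i$ are arbitrary, $F$ vanishes on every diagonal, so $F=0$. Thus $u$ is injective.

Now let $F$ and $t$ be as in (b), and put $\al=u(tF)$. For $g=(\sigma,\gamma)$, the number $\langle F,g\rangle$ has absolute value at least $1$ and has the sign of $\sigma_{i_\gamma}F(i_\gamma,j_\gamma)$. By \eqref{eq:approx}, we have $g\al>1$ if and only if $\sigma_{i_\gamma}=\sgn F(i_\gamma,j_\gamma)$. When we add the matrices $g$ with this property for a fixed $\gamma$, all entries other than $(i_\gamma,j_\gamma)$ cancel. Hence
\[
\sum_{g:\ g\al>1}g=2^{\#X-1}S_F.
\]
By (a) and injectivity, the stabilizer of $\al$ in $G$ has order $s(F)$. As $\al$ is a totally positive algebraic integer, it follows that
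\[
M(\al)^{s(F)}=\prod_{g:\ g\al>1}g\al=u\bigl(2^{\#X-1}t\,FS_F^\tp\bigr)=u\bigl(2^{\#X}t\,\tau(F)\bigr).\qedhere
\]
\end{proof}

Since $M$ maps $U$ to itself, part (b) can be applied repeatedly, as long as the matrices which arise are decided and have norm at most $\rho$.

\section{Networks}\label{sec:networks}

A \emph{network} is a finite set $Y$ of nodes together with a set $E\subset Y\times Y$ which contains no pair $(i,i)$. If $(i,j)\in E$, we say that $i$ \emph{reads} $j$. For a rational $Y\times Y$ matrix $A$ we define $\nu(A)$ by
\begin{equation}\label{eq:nu}
\nu(A)(\cdot,i)=\frac12\sum_{j:\ (i,j)\in E}\sgn A(i,j)\;A(\cdot,j),
\end{equation}
where $\sgn0=0$. This resembles \eqref{eq:tau}, but the positions which count are now prescribed in advance.

Fix a network and an integer $R\geq1$. We call $A$ \emph{admissible} if all its entries have absolute value at most $R$, and for each $(i,j)\in E$ either $A(i,j)=0$ or $\abs{A(i,j)}\geq1$. Let $\omega(A)$ be the number of $(i,j)\in E$ with $A(i,j)=0$.

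\begin{prop}\label{prop:network}
There are $\Gamma$ and $X$ as in \S\ref{sec:matrices}, a fixed point $*\in X$, an integer $J\geq1$, and an injective affine map $A\mapsto F(A)$ from $\QQ^{Y\times Y}$ to $\cM$, with $F(A)(*,*)=8$ for all $A$, such that the following hold.
\begin{enumerate}[(a)]
\item If $A$ is admissible and $\omega(A)=0$, then $F(A)$ is decided and $\tau(F(A))=F(\nu(A))$.
\item If $A$ and $\nu(A)$ are admissible and $\omega(A)>0$, then $F(A)$, $\tau(F(A))$ and $\tau^2(F(A))$ are decided, and $\tau^3(F(A))$ is a positive multiple of $\mathbf e_{**}$.
\item If $A$ has no zero column, then $s(F(A))=2^{\#X-J}$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. Throughout, $O(1)$ denotes a quantity bounded in terms of $Y$, $E$ and $R$, independently of $n$.

\subsection{The construction}
Call $p=(i,j)\in E$ \emph{one-way} if $(j,i)\notin E$. For large $n$, choose linearly independent vectors in $\Gamma=\FF_3^n$ as follows: a vector $e_i$ for each $i\in Y$, two vectors $b_p,c_p$ for each one-way pair $p$, and two further vectors $b,c$. For a one-way pair $p=(i,j)$ put $d_p=e_j-e_i$. Set
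\[
\kappa=16+4\,\#E,\qquad\Lambda=\kappa(R+1),\qquad H=8\cdot3^{n-1}.
\]
Let $\theta\in\{8,12,\ldots,8+4\,\#E\}$ be a parameter, so that $\theta\leq\kappa-8$. We define $X$ and a matrix $F(A,\theta)\in\cM$ by listing the orbits and the corresponding blocks. Entries which are not mentioned are zero.

The first three kinds of orbits are copies of $\Gamma$. Each has a few \emph{marked points} and a few \emph{designated positions}. In such a copy, the position $(x,x')$ lies on $D_{x-x'}$ and on no other diagonal.

\begin{enumerate}[(I)]
\item \emph{The main block.} Its marked points are the $e_i$, and its entry at $(e_i,e_j)$ is $\kappa A(i,j)$. The designated positions are the $(e_i,e_j)$ with $(i,j)\in E$.

\item \emph{A valve for each one-way pair $p$.} Its marked points are $0,b_p,c_p,d_p$, and in this order its entries are
\[
\begin{pmatrix}14&14&14&7\\14&14&14&7\\14&14&14&7\\2\Lambda&2\Lambda&2\Lambda&\Lambda\end{pmatrix}.
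\]
The designated positions are $(d_p,0)$ and the six positions $(x,x')$ with $x\neq x'$ in $\{0,b_p,c_p\}$.

\item \emph{The anchor.} Its marked points are $0,b,c$, and in this order its entries are
\[
\begin{pmatrix}2H&H&H\\2\kappa&\kappa&\kappa\\2\kappa&\kappa&\kappa\end{pmatrix}.
\]
The designated positions are $(0,0)$, $(0,b)$, $(0,c)$, $(b,0)$ and $(c,0)$.
\end{enumerate}

A \emph{line} is a subgroup $\{0,\gamma,-\gamma\}$ of order $3$ in $\Gamma$. We call it \emph{used} if it is spanned by the difference of two marked points of the same block. There are $O(1)$ used lines. By linear independence, different unordered pairs of marked points span different lines, with one exception: for a one-way pair $p=(i,j)$, the pair $\{e_i,e_j\}$ of the main block and the pair $\{0,d_p\}$ of the valve span the same line.

It follows that a used line $\{0,\pm\gamma\}$ is of one of two types. Either each of $D_\gamma$ and $D_{-\gamma}$ contains exactly one designated position, or neither contains any. In the second case we call the line \emph{closed}. The closed lines are spanned by $b-c$, by the vectors $d_p-b_p$ and $d_p-c_p$, and by the $e_i-e_j$ for distinct nodes neither of which reads the other. Fix one unused line $L_0$. The remaining orbits are the following.

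\begin{enumerate}
\item[(IV)] For each closed line $L$, an orbit $\Gamma/L$ with the entry $3\Lambda$ at $(0,0)$.
\item[(V)] For each unused line $L\neq L_0$, an orbit $\Gamma/L$ with the entry $10$ at $(0,0)$.
\item[(VI)] A fixed point $*$, with the entry $\theta$ at $(*,*)$.
\end{enumerate}

The entry of a block $\Gamma/L$ lies on $D_\gamma$ precisely for $\gamma\in L$, and $(*,*)$ lies on every diagonal. Finally, put $F(A)=F(A,8)$. This is an injective affine function of $A$.

The blocks (II)--(V) serve to occupy the diagonals on which the main block must not lead. The entry $\theta$ stays constant as long as it leads only the two nonzero diagonals of $L_0$. Once it gains another diagonal, it will overwhelm all other entries.

\subsection{The leaders}

\begin{lemma}\label{lem:leaders}
If $n$ is large enough, then $F(A,\theta)$ is decided for all admissible $A$ and all $\theta$ as above. The diagonal $D_0$ is led by the position $(0,0)$ of the anchor. The leaders of the other diagonals are given by the following table.
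\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
$\gamma\neq0$ & entries on $D_\gamma$ besides $\theta$ & leader\\\hline
$e_i-e_j$ with $(i,j)\in E$ & $\kappa A(i,j)$, and $7$ if one-way & designated if $A(i,j)\neq0$\\
$d_p$ with $p=(i,j)$ & $2\Lambda$ and $\kappa A(j,i)$ & designated\\
$\pm b_p,\ \pm c_p,\ \pm(b_p-c_p)$ & $14$ & designated if $\theta\leq12$\\
$\pm b,\ \pm c$ & one of $H$, $2\kappa$ & designated\\
in a closed line & $3\Lambda$ and one of size $\leq2\Lambda$ & the entry $3\Lambda$\\
in an unused line $\neq L_0$ & $10$ & the entry $10$ if $\theta=8$\\
in $L_0$ & none & $(*,*)$
\end{tabular}
\end{center}
Whenever a condition in the last column fails, the leader is $(*,*)$.
\end{lemma}

\begin{proof}
The middle column is read off from the construction. In the first row we have $\kappa\geq\theta+7+1$, which gives the claim if $A(i,j)\neq0$, and $\theta\geq7+1$, which gives it if $A(i,j)=0$. The second, fourth and fifth rows follow from $\Lambda=\kappa R+\kappa$, from $\theta\leq\kappa-8$, and from $H\geq\kappa$ for large $n$. In the third and sixth rows, $\theta$ is a multiple of $4$, so it differs from $14$ and from $10$ by at least $2$. The last row is clear.

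There are $(3^n-1)/2$ lines, so the blocks (V) contribute at most $5\cdot3^n$ to $D_0$. The entry $(0,0)$ of the anchor is $2H=\frac{16}3\cdot3^n$, and all other entries on $D_0$ contribute $O(1)$ in total. Hence the anchor leads $D_0$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:network}]
Let $A$ be admissible. We compute $\tau(F(A,8))$ block by block, using \eqref{eq:tau} and Lemma \ref{lem:leaders}.
\begin{itemize}
\item In the main block the leaders are the designated positions with nonzero entries. By \eqref{eq:nu}, $\kappa A$ is replaced by $\kappa\,\nu(A)$.
\item The marked columns of a valve have the form $(2v,2v,2v,v)$. Each of the first three is replaced by $\frac12(2v+2v)$ and the last by $\frac12(2v)$, so the valve is unchanged.
\item The marked columns of the anchor have the form $(2v,v,v)$. The first is replaced by $\frac12(2v+v+v)$ and the other two by $\frac12(2v)$, so the anchor is unchanged.
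\item The entry of each block (IV) or (V) leads exactly two diagonals, so it is unchanged.
\item The position $(*,*)$ leads $2+\omega(A)$ diagonals.
\end{itemize}
Unmarked columns remain zero, because their rows contain no leader. Therefore
\[
\tau(F(A,8))=F\bigl(\nu(A),\,8+4\omega(A)\bigr),
\]
which proves (a).

Under the assumptions of (b), we have $\tau(F(A))=F(\nu(A),\theta)$ with $\theta\geq12$, and this matrix is decided by Lemma \ref{lem:leaders}. In it, $(*,*)$ leads $D_\gamma$ for all nonzero $\gamma$ in unused lines. So the matrix $F'=\tau^2(F(A))$ satisfies
\[
F'(*,*)\geq6\cdot3^n-O(1),
\]
and its blocks (V) are zero. The anchor is again unchanged. The blocks (I), (II) and (IV) contained only $O(1)$ leaders, so in $F'$ they have $O(1)$ nonzero entries, each of size $O(1)$. A diagonal contains only one position from the row $0$ of the anchor. Hence on any diagonal of $F'$, the entries other than $F'(*,*)$ have total absolute value at most
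\[
2H+O(1)=\tfrac{16}3\cdot3^n+O(1).
\]
For large $n$, the position $(*,*)$ therefore leads every diagonal of $F'$. By \eqref{eq:tau}, $\tau(F')$ is a positive multiple of $\mathbf e_{**}$. This proves (b).

For (c), let $F=F(A)$ and $g=(\sigma,\gamma)$. Column $i$ of $Fg^\tp$ is $\sigma_i$ times column $i-\gamma$ of $F$. If $Fg^\tp=F$, then translation by $\gamma$ preserves the set $\{0,b,c\}$ of nonzero columns of the anchor. This set is not a coset of a line, so $\gamma=0$. For $\gamma=0$, the condition is that $\sigma_i=1$ for each nonzero column $i$ of $F$. The number $J$ of these columns is the same for all $A$ without zero columns.
\end{proof}

\section{Piecewise affine maps and proof of Theorem \ref{thm:universal}}\label{sec:universal}

Let $I$ be a finite set. We call a map $\Psi\colon\QQ^I\to\QQ^I$ \emph{elementary} if each of its coordinates has one of the two forms
\begin{align}
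\Psi_k(z)&=a_k+\sum_{l\neq k}a_{kl}z_l,\qquad a_k\in\QQ,\quad a_{kl}\in\tfrac12\ZZ,\label{eq:affine}\\
\Psi_k(z)&=\abs{z_l}\qquad\text{for some }l=l(k)\neq k,\label{eq:absolute}
\end{align}
and both forms occur. The coordinates $z_{l(k)}$ in \eqref{eq:absolute} are said to be \emph{tested}.

\begin{lemma}\label{lem:elementary}
For every elementary map $\Psi$ there are a network $(Y,E)$ and an injective affine map $z\mapsto A(z)$ from $\QQ^I$ to $\QQ^{Y\times Y}$ such that:
\begin{enumerate}[(a)]
\item $\nu(A(z))=A(\Psi(z))$ for all $z$;
\item for each $(i,j)\in E$, the function $A(z)(i,j)$ is either the constant $1$ or $\pm$ a tested coordinate, and every tested coordinate occurs in this way;
\item $A(z)$ never has a zero column.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the rational vector space with basis $w$ and $v_k$ for $k\in I$. To each node $i$ we will attach a vector $x_i(z)\in V$ and a linear form $\ell_i$ on $V$ which does not depend on $z$. We then put $A(z)(i,j)=\ell_i(x_j(z))$. Part (a) will follow from the identity
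\begin{equation}\label{eq:update}
\frac12\sum_{j:\ (i,j)\in E}\sgn\ell_i(x_j(z))\;x_j(z)=x_i(\Psi(z)).
\end{equation}

Fix an integer $r_0\geq1$ with $r_0\geq2\abs{a_{kl}}$ for all $k,l$. The \emph{principal} nodes are the triples $i=(k,\delta,r)$ with $k\in I$, $\delta\in\{\pm1\}$ and $1\leq r\leq r_0$. They carry the vectors
\[
x_i(z)=v_k+\delta z_kw.
\]
Each principal node $i$ has three further nodes, its \emph{sources}. Each of these reads the other two, and $i$ reads one of them. All three carry the form $\ell_i$ and a constant vector $\xi_i$, which will satisfy $\ell_i(\xi_i)=1$. Then \eqref{eq:update} holds at the sources. It remains to specify, for $i=(k,\delta,r)$, the form $\ell_i$, the vector $\xi_i$, and the principal nodes read by $i$.

Suppose that $\Psi_k$ has the form \eqref{eq:affine}. For each $l$ with $a_{kl}\neq0$, let $i$ read the nodes $(l,\delta\sgn a_{kl},r')$ with $1\leq r'\leq2\abs{a_{kl}}$. Put
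\begin{gather*}
\xi_i=2v_k+2\delta a_kw-2\sum_{l\neq k}\abs{a_{kl}}v_l,\\
\ell_i(w)=0,\qquad\ell_i(v_l)=1\ \ (l\neq k),\qquad\ell_i(v_k)=\frac12+\sum_{l\neq k}\abs{a_{kl}}.
\end{gather*}
Then $\ell_i$ takes the value $1$ on all vectors read by $i$, including $\xi_i$. Their sum is $2v_k+2\delta\Psi_k(z)w$, as required.

Suppose that $\Psi_k(z)=\abs{z_l}$. Let $i$ read $(l,1,1)$ and $(l,-1,1)$, and put
\[
\xi_i=2v_k,\qquad\ell_i(w)=\delta,\qquad\ell_i(v_k)=\tfrac12,\qquad\ell_i(v_{k'})=0\ \ (k'\neq k).
\]
The values of $\ell_i$ on the three vectors read by $i$ are $\delta z_l$, $-\delta z_l$ and $1$. The signed sum of these vectors is
\[
\sgn(\delta z_l)\bigl((v_l+z_lw)-(v_l-z_lw)\bigr)+2v_k=2v_k+2\delta\abs{z_l}w,
\]
also when $z_l=0$. This proves (a) and (b).

A form $\ell_i$ of the second kind does not vanish at $w$, so row $i$ of $A(z)$ determines $z$. A form of the first kind is positive on the vectors of all principal nodes, and $\ell_i(\xi_i)=1$ for every principal node $i$. This gives (c).
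\end{proof}

Now let a piecewise affine system and a compact set $\Omega$ be given as in Theorem \ref{thm:universal}. We first add a fixed point. Adjoin a form $y_1-c_0$, with $c_0\in\ZZ$, which is negative on $\Omega$. Declare all chambers on its positive side to be non-halting, with $\Phi$ equal to the identity there. Choose a point $y^*\in\ZZ[\frac12]^m$ in one of these chambers and add it to $\Omega$. It suffices to prove the theorem for this new system. We extend $\Phi$ to the halting chambers by the constant value $y^*$.

\begin{lemma}\label{lem:program}
For every sufficiently large $N$ there are finite sets $I_0,\ldots,I_N$, with $I_0=I_N=\{1,\ldots,m\}$, and maps $\varphi_r\colon\RR^{I_{r-1}}\to\RR^{I_r}$ for $1\leq r\leq N$, with the following properties.
\begin{enumerate}[(a)]
\item Each coordinate of each $\varphi_r$ is either a rational affine form whose linear coefficients lie in $\frac12\ZZ$, or the absolute value of one coordinate. Both kinds occur.
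\item We have $\varphi_N\circ\cdots\circ\varphi_1=\Phi$ on $\Omega$.
\item When this composition is evaluated at $y\in\Omega$, all absolute values taken are at least $1$, with one exception: if $y$ lies in a halting chamber, exactly one of them is $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_1,h_2,\ldots$ be the finitely many forms which define the chambers. Multiplying them by a power of $2$, we may assume that $\abs{h_k}\geq2$ on $\Omega$. Let $\Phi_1,\ldots,\Phi_m$ be the coordinates of $\Phi$, and let $\Phi_0$ be $0$ on the halting chambers and $1$ on the others. For $0\leq j\leq m$ and a chamber $C$, let $\Phi_{j,C}$ be the affine form which agrees with $\Phi_j$ on $C$. Choose an integer $B$ such that $\abs{\Phi_{j,C}}\leq B-1$ on $\Omega$ for all $j$ and $C$.

For $y\in\Omega$, we first compute
\[
\chi_k=\tfrac12\bigl(\abs{h_k(y)+1}-\abs{h_k(y)-1}\bigr)=\sgn h_k(y).
\]
Let $\chi_k(C)$ be the sign of $h_k$ on $C$, and compute
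\[
w_{j,C}=\Phi_{j,C}(y)+B-B\sum_k\bigl(1-\chi_k(C)\chi_k\bigr).
\]
The sum over $k$ is $0$ if $y\in C$, and at least $2$ otherwise. Hence $w_{j,C}=\Phi_j(y)+B\geq1$ if $y\in C$, and $w_{j,C}\leq-1$ otherwise. It follows that
\[
\Phi_j(y)=-B+\tfrac12\sum_C\bigl(w_{j,C}+\abs{w_{j,C}}\bigr).
\]
Finally we compute $\abs{\Phi_0(y)}$ and discard it, keeping only $\Phi_1(y),\ldots,\Phi_m(y)$. The absolute values taken satisfy (c).

An affine map with coefficients in $\ZZ[\frac12]$ is an integral affine map followed by several halvings, and values which are needed later can be carried along unchanged. So the computation splits into steps as in (a). Adding identity maps, we can make the number of steps any sufficiently large integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Apply Lemma \ref{lem:program} with $N\geq2$ so large that $2^N$ clears the denominators of all coefficients of $\Phi$. Let $I$ be the disjoint union of $I_0,\ldots,I_{N-1}$, so that a vector in $\QQ^I$ has $N$ layers. Let $\Psi$ be the map which applies $\varphi_r$ to layer $r-1$ and writes the result in layer $r$ modulo $N$. This map is elementary.

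For $y\in\QQ^m$ and $0\leq r<N$, let $z^{r}(y)\in\QQ^I$ be the vector whose layer $r$ is $\varphi_r\circ\cdots\circ\varphi_1(y)$, and whose layer $r'$ is $\varphi_{r'}\circ\cdots\circ\varphi_1(y^*)$ for each $r'\neq r$. An empty composition is the identity. Let $A(z)$ be given by Lemma \ref{lem:elementary}, and put $A_r(y)=A(z^r(y))$. Since $\Phi(y^*)=y^*$, for $y\in\Omega\cap\QQ^m$ we have
\begin{equation}\label{eq:pipeline}
\nu(A_r(y))=A_{r+1}(y)\quad(0\leq r<N-1),\qquad\nu(A_{N-1}(y))=A_0(\Phi(y)).
\end{equation}
As $\Omega$ is compact, the entries of all the matrices $A_r(y)$ with $y\in\Omega\cap\QQ^m$ are bounded by one integer $R$. By Lemmas \ref{lem:elementary}(b) and \ref{lem:program}(c), these matrices are admissible. Moreover, $\omega(A_r(y))=0$ for all $r$ if $y$ lies in a non-halting chamber, whereas $\omega(A_r(y))>0$ for exactly one $r$ if $y$ lies in a halting chamber.

Apply Proposition \ref{prop:network} to this network and this $R$. The norms $\norm{F(A)}_1$ are bounded for admissible $A$. So we can choose $\rho\geq1$ which bounds the norms of $F(A)$, $\tau(F(A))$ and $\tau^2(F(A))$ for all admissible $A$, whenever these are defined. Let $K$ and $u$ be given by Lemma \ref{lem:field} and Proposition \ref{prop:units}.

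The map $y\mapsto F(A_0(y))$ is affine and injective. Write
\[
F(A_0(y))=F_0+y_1F_1+\cdots+y_mF_m.
\]
The matrices $F_1,\ldots,F_m$ are linearly independent and vanish at $(*,*)$, while $F_0(*,*)=8$. Hence $F_0,\ldots,F_m$ are linearly independent. Let $\Delta\geq1$ be a common denominator of their entries, and put
\[
\eta_k=u(\Delta F_k)\in U\quad(0\leq k\leq m),\qquad q=2^{JN}.
\]
The $\eta_k$ are multiplicatively independent, because $u$ is injective, and
\[
\al(t,y)=u\bigl(\Delta t\,F(A_0(y))\bigr).
\]

Let $y\in\Omega\cap\QQ^m$ and suppose that $\omega(A_r(y))=0$. By Lemma \ref{lem:elementary}(c), Proposition \ref{prop:network}(a),(c) and Proposition \ref{prop:units}(b), we have
\begin{equation}\label{eq:step}
M\bigl(u(t_1F(A_r(y)))\bigr)=u\bigl(2^Jt_1F(\nu(A_r(y)))\bigr)
\end{equation}
for every rational $t_1>0$ such that $u(t_1F(A_r(y)))\in U$.

If $y$ lies in a non-halting chamber, we apply \eqref{eq:step} for $r=0,\ldots,N-1$ and use \eqref{eq:pipeline}. This gives
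\[
M^{(N)}(\al(t,y))=u\bigl(\Delta qt\,F(A_0(\Phi(y)))\bigr).
\]
Since $2^N$ divides $q$, we have $qt\,\Phi(y)\in\ZZ^m$, and the right side is $\al(qt,\Phi(y))$. This proves (a).

If $y$ lies in a halting chamber, let $r$ be the index with $\omega(A_r(y))>0$. By \eqref{eq:step}, we have $M^{(r)}(\al(t,y))=u(t_1F(A_r(y)))$ with $t_1>0$. The matrix $\nu(A_r(y))$ is $A_{r+1}(y)$ or $A_0(y^*)$, so it is admissible. Proposition \ref{prop:network}(b) and three applications of Proposition \ref{prop:units}(b) now give
\[
\beta:=M^{(r+3)}(\al(t,y))=u(t_2\mathbf e_{**})
\]
for some rational $t_2>0$. Since $\mathbf e_{**}g^\tp=\pm\mathbf e_{**}$ for all $g\in G$, and both signs occur, the conjugates of $\beta$ are $\beta$ and $\beta^{-1}$. We have $\beta\geq1$ because $\beta$ is a Mahler measure, and $\beta\neq1$ because $u$ is injective. So $\beta$ is a quadratic unit with $M(\beta)=\beta$. This proves (b).
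\end{proof}

\section{Undecidability and proofs of Theorems \ref{thm:undecidable} and \ref{thm:recursion}}\label{sec:undecidable}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
Fix a universal Turing machine with one two-sided tape, whose head moves left or right at every step. Number its states by nonnegative integers and its symbols by $0,\ldots,s-1$, with $0$ the blank. Let $B\geq2s$ be a power of $2$. Following \cite{Moore,KCG}, we encode configurations by points of the plane. Suppose that the state is $p$, the scanned symbol is $a_0$, the symbols to its right are $a_1,a_2,\ldots$, and the symbols to its left are $c_0,c_1,\ldots$, with almost all symbols blank. The code of this configuration is
\[
y=\Bigl(sp+\sum_{i\geq0}c_iB^{-i},\ \sum_{i\geq0}a_iB^{-i}\Bigr)\in\QQ^2.
\]
Since $(s-1)/(B-1)\leq\frac12$, the point $y$ lies in the square
\[
Q(p,c_0,a_0)=[sp+c_0,\,sp+c_0+\tfrac12]\times[a_0,\,a_0+\tfrac12].
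\]
Let $\Omega$ be the union of the finitely many squares $Q(p,c,a)$. Finitely many forms $y_1-j+\frac14$ and $y_2-j+\frac14$, with $j\in\ZZ$, place these squares in different chambers.

If $p$ is a halting state, we declare the chamber of $Q(p,c,a)$ to be halting. Otherwise, suppose that in state $p$ on the symbol $a$ the machine writes $a'$ and enters the state $p'$. On the chamber of $Q(p,c,a)$ we put
\[
\Phi(y)=\begin{cases}
\bigl(sp'+a'+B^{-1}(y_1-sp),\ B(y_2-a)\bigr)&\text{if the head moves right,}\\[2pt]
\bigl(sp'+B(y_1-sp-c),\ c+B^{-1}(y_2-a+a')\bigr)&\text{if the head moves left.}
\end{cases}
\]
On all other chambers we let $\Phi$ be the identity. Then $\Phi$ sends the code of a non-halting configuration to the code of its successor.

Let $K$ and $\eta_0,\eta_1,\eta_2$ be given by Theorem \ref{thm:universal}. From an input for the machine, compute the code $y$ of the initial configuration and an integer $t\geq1$ with $ty\in\ZZ^2$. As long as the machine has not halted before step $n$, we have
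\[
M^{(Nn)}(\al(t,y))=\al(q^nt,\Phi^n(y)).
\]
If the machine never halts, these numbers are pairwise distinct, because the $\eta_k$ are multiplicatively independent and the exponents $q^nt$ of $\eta_0$ are distinct. If the machine halts, the orbit is finite by Theorem \ref{thm:universal}(b). Thus the computable map which sends the input to $(t,ty_1,ty_2)$ reduces the halting problem to the set in the theorem.

Conversely, $M$ is computable on algebraic numbers, and equality of algebraic numbers is decidable. So the set in the theorem is recursively enumerable, and hence it reduces to the halting problem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nobound}]
Given such a function $f$, we could decide whether a unit $\al\in K$ is preperiodic by looking for a repetition among the numbers $M^{(n)}(\al)$ with $0\leq n\leq f(\lceil M(\al)\rceil)$. This contradicts Theorem \ref{thm:undecidable}.
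\end{proof}

\begin{rmk}
The wandering units of $K$ do not form a recursively enumerable set. The units for which ZFC proves that they wander do form such a set, and if ZFC is consistent then they all do wander. So, if ZFC is consistent, $K$ contains a wandering unit which cannot be proved in ZFC to wander.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:recursion}]
Consider the system on $\RR^2$ with no halting chamber given by
\[
\Phi(y_1,y_2)=\begin{cases}(2y_1,\,y_2)&\text{if }y_1<\frac34,\\(y_2/2,\,y_2/2)&\text{if }y_1>\frac34,\end{cases}
\qquad\Omega=\bigl([0,\tfrac12]\cup\{1\}\bigr)\times[0,1].
\]
The orbit $y^{(n)}=\Phi^n(1,1)$ stays in $\Omega$. It consists of the consecutive runs
\[
(2^{-j},2^{-j}),\ (2^{1-j},2^{-j}),\ \ldots,\ (1,2^{-j})\qquad(j=0,1,2,\ldots).
\]
Apply Theorem \ref{thm:universal} and put $\al=\eta_0\eta_1\eta_2$. Then
\[
x_n:=q^{-n}\log M^{(Nn)}(\al)=\log\eta_0+y^{(n)}_1\log\eta_1+y^{(n)}_2\log\eta_2.
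\]

Suppose that $\log M^{(n)}(\al)$ eventually satisfies a linear homogeneous recursion. This property is preserved by passing to an arithmetic progression, by multiplying with a geometric sequence, and by taking linear combinations of shifts. So it also holds for
\[
x_n'=x_{n+2}-3x_{n+1}+2x_n.
\]
Within a run, the first coordinate doubles at each step and the second is constant. Hence $x'_n$ vanishes for $j-1$ consecutive indices in the $j$th run. Once $j$ is large, the recursion forces all later terms $x_n'$ to vanish as well. Therefore $x_n=C+C'2^n$ for all large $n$, with constants $C$ and $C'$. Since $x_n$ is bounded, it is eventually constant. But for every $j\geq1$, the first two values of $x_n$ in the $j$th run differ by $2^{-j}\log\eta_1\neq0$. This is a contradiction.
\end{proof}

\end{document}
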